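\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\dv}{\preccurlyeq}

\begin{document}
\title{Garside groups, the Yang-Baxter equation\\ and the complexity of conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Garside group with a quadratic presentation whose conjugacy problem is PSPACE-complete, which is the highest complexity possible for a Garside group. In the same group, shortest conjugating elements can be exponentially long and the solvability of systems of equations is undecidable. Up to a direct factor $\Z^2$, the group is the structure group of a finite involutive set-theoretical solution of the Yang-Baxter equation and a cocompact lattice in a product of two trees. So the three results also hold for a CAT(0) group.
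\end{abstract}

\section{Introduction}
Garside groups were introduced in \cite{DP,Deh} as a general setting for Garside's solution of the word and conjugacy problems in the braid groups \cite{Gar}. In every Garside group, the word problem can be solved in quadratic time and the conjugacy problem in exponential time \cite{Deh,Pic}. The conjugacy algorithms compute a finite set of distinguished conjugates, and much work has gone into making this set small: the super summit set \cite{EM} was replaced by the ultra summit set \cite{Geb}, and then by the set of sliding circuits \cite{GG}. The goal is a polynomial algorithm, first of all for the braid groups \cite{BGG}.

Chouraqui found a large family of Garside groups in the theory of the Yang-Baxter equation \cite{Cho}. She considers Garside monoids with $N$ generators and $N(N-1)/2$ relations whose sides have length two. She proves that those in which no word occurs twice among the relations correspond exactly to the finite non-degenerate involutive set-theoretical solutions. The groups of these monoids are virtually abelian \cite{ESS,GV}, so conjugacy and equations in them reduce to linear algebra over $\Z$. We show that if only the condition on repeated words is removed, then conjugacy becomes as hard as it can be in any Garside group.

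\begin{thmA}\label{A}
There is a Garside monoid $M$ with $N$ generators and $N(N-1)/2$ relations, all of whose sides have length two, such that its group of fractions $G$ has the following properties.\\
$(i)$ The conjugacy problem of $G$ is PSPACE-complete. It remains so for rigid elements of $M$.\\
$(ii)$ For every power $n$ of $3$, there are two conjugate rigid elements of $M$ of length $n+1$ such that every element conjugating one to the other has length at least $n2^{n-1}-1$. Their set of sliding circuits has at least $n2^{n-1}$ elements.\\
$(iii)$ No algorithm decides whether a finite system of equations in three unknowns, with coefficients in $G$, has a solution in $G$.
\end{thmA}

Here $G$ is a single fixed group, and completeness refers to polynomial-time many-one reductions. In any Garside group the conjugacy problem is in PSPACE and conjugators of at most exponential length suffice (Proposition \ref{upper}). So $(i)$ determines the worst-case complexity of conjugacy in Garside groups: they all have a polynomial conjugacy algorithm if and only if $\mathrm P=\mathrm{PSPACE}$. Statements $(ii)$ and $(iii)$ do not depend on any hypothesis from complexity theory.

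The group $G$ also comes from an involutive solution of the Yang-Baxter equation, this time a degenerate one.

\begin{thmA}\label{B}
The group $G$ is isomorphic to $\Gamma\times\Z^2$, where $\Gamma$ is the structure group of a finite involutive set-theoretical solution of the Yang-Baxter equation, and $\Gamma$ acts freely and cocompactly on a product of two locally finite trees. The group $\Gamma$ has a PSPACE-complete conjugacy problem and exponential conjugator length, and the solvability of finite systems of equations over $\Gamma$ is undecidable.
\end{thmA}

In particular, $\Gamma$ is a CAT(0) group and is biautomatic \cite{NR}. So the exponential upper bound on conjugator length in CAT(0) groups \cite[III.$\Gamma$.1]{BH} cannot be improved.

The proof turns conjugation by a generator into one step of a computation. The difficulty is that a relation $ba=a'b'$ of $\Gamma$ is determined by any two adjacent sides of the corresponding square. This excludes the usual rules which move the head of a machine along a tape. We use instead relations that are linear over $\F_3$. When the length of a word is a power of $3$, a linear change of coordinates turns the word into a queue, and one extra letter can read from this queue and write to it.

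We are not aware of an earlier hardness result of this kind for conjugacy in a fixed Garside or CAT(0) group. The results known for the standard examples go in the other direction. Conjugator length is linear in mapping class groups \cite{Tao}, and Garside methods solve the conjugacy problem of the four-strand braid group in cubic time \cite{CW}. In right-angled Artin groups, conjugacy is decidable in linear time \cite{CGW} and the solvability of equations is decidable \cite{DM}. Our theorems give no lower bound for the braid groups themselves.

Several ingredients come from earlier work. The groups of Section 3.1 are fundamental groups of the complete square complexes of Wise \cite{Wise} and Burger and Mozes \cite{BM}. Glasner and Mozes relate these to bireversible automata \cite{GM}, and Vdovina obtains solutions of the Yang-Baxter equation from complexes covered by products of trees \cite{Vd}. Haettel and Huang show that many non-positively curved groups become Garside after taking a direct product with $\Z$ \cite{HH}. The quadratic structure of Section 3.2 is a variant of that idea, and is a crossed product in the sense of \cite{Pic2,GT}. Our linear relations form an automaton of the lamplighter type studied in \cite{BDR,SS}, where affine maps like those of Section 6.1 also appear. The closest negative results known to us concern other problems: tilings by four-way deterministic tiles \cite{KP,Luk}, finite covers of square complexes \cite{BW}, and the word problem in groups generated by automata \cite{WW}.

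Section 2 recalls what we need about Garside groups and proves the upper bounds. In Section 3, we describe a class of involutive solutions and attach a Garside group to each of them. In Section 4, we build such a solution from a queue machine and show that conjugacy follows the computations of the machine. Section 5 contains the lower bounds for conjugacy and an application to the extraction of roots. Section 6 deals with equations.

\section{Garside monoids and groups}
\subsection{Definitions}
The facts in this subsection can be found in \cite{Deh,GG}. A monoid $M$ is \emph{Garside} if it is atomic and cancellative, any two elements have a left and a right gcd and lcm, and there is an element $\Delta$ whose left and right divisors coincide, are finite in number and generate $M$. These divisors are the \emph{simple} elements.

The monoid $M$ embeds in its group of fractions $G$. Write $x\dv y$ if $x^{-1}y\in M$. This is a lattice order on $G$, and we denote its meet by $\wedge$. It is preserved by all left multiplications and by right multiplication by $\Delta^{\pm1}$. An element $x$ satisfies $1\dv x\dv\Delta^k$ if and only if it is a product of $k$ simple elements.

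A product $s_1\cdots s_\ell$ of simple elements different from $1$ and $\Delta$ is in \emph{normal form} if $s_is_{i+1}\wedge\Delta=s_i$ for $i<\ell$. It is \emph{rigid} if also $s_\ell s_1\wedge\Delta=s_\ell$. Every rigid conjugate of $x$ belongs to the set of sliding circuits of $x$, and hence to its ultra summit set and its super summit set. We need nothing else about these sets.

\subsection{An upper bound for the conjugacy problem}
The next result follows from the classical convexity argument of \cite{EM,Pic}, which we include for completeness.

\begin{prop}\label{upper}
Let $G$ be a Garside group. Then its conjugacy problem is in PSPACE, and two conjugate elements of length at most $\ell$ are conjugate by an element of length $2^{O(\ell)}$.
\end{prop}
\begin{proof}
Use the simple elements as generators. The set $I=\{z:\Delta^{-\ell}\dv z\dv\Delta^{\ell}\}$ contains all the elements of length at most $\ell$. It consists of the products of $\Delta^{-\ell}$ with $2\ell$ simple elements, so $|I|=2^{O(\ell)}$.

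Let $x,y\in I$ and $y=c^{-1}xc$. Some positive power of $\Delta$ is central, so we may assume $c\in M$. Put $c_k=c\wedge\Delta^k$. Then
\[
xc_k=cy\wedge\Delta^k(\Delta^{-k}x\Delta^k)\dv c\Delta^\ell\wedge\Delta^{k+\ell}=c_k\Delta^\ell ,
\]
and in the same way $c_k\Delta^{-\ell}\dv xc_k$. So $c_k^{-1}xc_k\in I$. Moreover $c_k\dv c_{k+1}\dv c_k\Delta$, $c_0=1$, and $c_k=c$ for large $k$. Hence $x$ and $y$ are joined inside $I$ by a chain of conjugations by simple elements. A shortest such chain has fewer than $|I|$ steps. It can be guessed one step at a time and verified in polynomial space, and Savitch's theorem \cite{Sav} concludes the proof.
\end{proof}

\section{From two-block solutions to Garside groups}
\subsection{The structure group of a two-block solution}
A \emph{set-theoretical solution} is a set $Y$ with a bijection $S:Y^2\to Y^2$ such that $S^{12}S^{23}S^{12}=S^{23}S^{12}S^{23}$. It is \emph{involutive} if $S^2=\mathrm{id}$. Its \emph{structure group} is generated by $Y$, with a relation $xy=x'y'$ whenever $S(x,y)=(x',y')$ \cite{ESS}.

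\begin{defn}\label{twoblock}
Let $A$ and $B$ be disjoint non-empty finite sets. Let
\[
\theta:B\times A\to A\times B,\qquad\theta(b,a)=(g_b(a),f_a(b)),
\]
be a bijection such that all the maps $g_b:A\to A$ and $f_a:B\to B$ are bijective. The \emph{two-block solution} of $\theta$ is the pair $(A\cup B,S)$, where $S$ is $\theta$ on $B\times A$, is $\theta^{-1}$ on $A\times B$, and is the identity on $A^2$ and on $B^2$.
\end{defn}

This is an involutive solution. Indeed, if the first and last letters of a triple lie in the same block, then both sides of the braid relation fix the triple. Otherwise one of these two letters is alone in its block, and both sides move it across the other two letters. The structure group is
\[
\Gamma=\operatorname{Gp}\langle A\cup B\mid ba=g_b(a)f_a(b),\ a\in A,\ b\in B\rangle .
\]
Write $A^\pm=A\cup A^{-1}$ and $B^\pm=B\cup B^{-1}$. A defining relation $ba=a'b'$ can be written in four ways:
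\begin{equation}\label{signed}
ba=a'b',\quad b^{-1}a'=ab'^{-1},\quad b'a^{-1}=a'^{-1}b,\quad b'^{-1}a'^{-1}=a^{-1}b^{-1}.
\end{equation}
By Definition \ref{twoblock}, any one of the pairs $(b,a)$, $(b,a')$, $(b',a)$, $(b',a')$ can be prescribed arbitrarily and then determines the relation. So each word in $B^\pm A^\pm$ is the left side of exactly one relation \eqref{signed}. This means that the link of the vertex in the presentation complex is the complete bipartite graph on $A^\pm$ and $B^\pm$. Such a complex is covered by a product of trees, and we use this fact in the following standard form.

\begin{prop}[\cite{BM,Wise}]\label{trees}
The subgroups $F_A=\langle A\rangle$ and $F_B=\langle B\rangle$ of $\Gamma$ are free on $A$ and on $B$. Every $g\in\Gamma$ can be written uniquely as $hv$ and uniquely as $v'h'$, with $h,h'\in F_A$ and $v,v'\in F_B$. The group $\Gamma$ acts on two locally finite trees $T_A$ and $T_B$, with base vertices $o_A$ and $o_B$, so that the action on $T_A\times T_B$ is free and is transitive on the vertices, and
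\[
d(o_A,go_A)=|h|=|h'|,\qquad d(o_B,go_B)=|v|=|v'| .
\]
\end{prop}

We denote these two numbers by $|g|_A$ and $|g|_B$. They are subadditive and do not exceed the word length of $g$. Multiplication on either side by an element of $F_B$ does not change $|g|_A$, and the same holds with $A$ and $B$ exchanged.

\subsection{The Garside structure}
Let $X=A^\pm\cup B^\pm$. We now regard $X$ as an alphabet of $N=2|A|+2|B|$ positive letters, and write $\bar x$ for the letter $x^{-1}$. Let $R$ consist of the relations \eqref{signed}, together with a relation $x\bar x=y\bar y$ for each unordered pair of distinct letters of $A^\pm$ and for each such pair in $B^\pm$. For any two distinct letters there is exactly one relation whose sides begin with these letters. So $|R|=N(N-1)/2$.

\begin{thm}\label{garside}
The monoid $M=\operatorname{Mon}\langle X\mid R\rangle$ is Garside. Its group of fractions is $G=\Gamma\times\Z^2$, where the factor $\Gamma$ is generated by $A\cup B$. Every non-empty word in the letters of $A$ represents a rigid element.
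\end{thm}

The lattice property comes from the following lemma.

\begin{lem}\label{lattice}
Let $T$ be a tree with base vertex $o$. Let $L(T)$ be the set of pairs $(p,i)$, where $p$ is a vertex and $i$ is an integer with $i\equiv d(o,p)\bmod2$. Put $(p,i)\le(p',i')$ if $d(p,p')\le i'-i$. Then $L(T)$ is a lattice.
\end{lem}
\begin{proof}
Let $(p,i)$ and $(p',i')$ be incomparable, so that $d(p,p')>|i-i'|$. Put $k=(i+i'+d(p,p'))/2$, which is an integer. Let $m$ be the vertex of the segment $[p,p']$ at distance $k-i$ from $p$ and $k-i'$ from $p'$. Then $(m,k)\in L(T)$ is an upper bound of the two pairs. Let $(z,j)$ be another upper bound. The vertex $m$ lies on $[z,p]$ or on $[z,p']$, say on $[z,p]$. Then $d(z,m)=d(z,p)-(k-i)\le j-k$. So $(m,k)$ is the join. Meets exist because $(p,i)\mapsto(p,-i)$ reverses the order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{garside}]
The exponent sums in $A$ and in $B$ are homomorphisms $e_A,e_B:\Gamma\to\Z$, and they have the same parities as $|\cdot|_A$ and $|\cdot|_B$. Define a group and a submonoid of it by
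\begin{align*}
G&=\{(g,i,j)\in\Gamma\times\Z^2:\ i\equiv|g|_A,\ j\equiv|g|_B\bmod2\},\\
M'&=\{(g,i,j)\in G:\ i\ge|g|_A,\ j\ge|g|_B\}.
\end{align*}
Identify $g\in\Gamma$ with $(g,e_A(g),e_B(g))$. Then $G$ is the direct product of $\Gamma$ with the free abelian group on $(1,2,0)$ and $(1,0,2)$.

Send $a\in A^\pm$ to $(a,1,0)$ and $b\in B^\pm$ to $(b,0,1)$. This respects $R$, so it defines a homomorphism $M\to M'$. In $M$, let $\delta_A$ be the common value of the words $a\bar a$, $a\in A^\pm$, and define $\delta_B$ likewise. We have $a\delta_A=a\bar aa=\delta_Aa$ for $a\in A^\pm$, and similarly for $B^\pm$. By \eqref{signed}, the letters of $A^\pm$ in a word can be moved to the left. So every element of $M$ has the form $\delta_A^kh\delta_B^lv$, where $k,l\ge0$ and $h,v$ are reduced words in $A^\pm$ and $B^\pm$. Its image is $(hv,2k+|h|,2l+|v|)$. By Proposition \ref{trees}, every element of $M'$ arises from exactly one such expression. Hence $M\cong M'$. In particular $M$ is cancellative. It is atomic, since the relations preserve length.

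We have $(g,i,j)\dv(g',i',j')$ if and only if $d(go_A,g'o_A)\le i'-i$ and $d(go_B,g'o_B)\le j'-j$. By Proposition \ref{trees}, the map
\[
(g,i,j)\mapsto\big((go_A,i),(go_B,j)\big)
\]
is therefore an isomorphism from $(G,\dv)$ onto the lattice $L(T_A)\times L(T_B)$. So $M=\{x:1\dv x\}$ is a lattice for left divisibility. The anti-automorphism $(g,i,j)\mapsto(g^{-1},i,j)$ of $M$ gives the same for right divisibility.

The element $\Delta=(1,2,2)$ is central, so its left and right divisors coincide. They are finite in number and include $X$. Thus $M$ is Garside. Its group of fractions is $G$, because $G=\bigcup_k\Delta^{-k}M$. Finally, for $a,a'\in A$, the meet of $(aa'o_A,2)$ and $(o_A,2)$ is $(ao_A,1)$. So $aa'\wedge\Delta=a$, which proves the last assertion.
\end{proof}

\section{From queue machines to structure groups}
\subsection{Queue machines}
A \emph{queue machine} consists of a finite set $Q$ of states, a finite alphabet $\Sigma$, and a non-empty set $\Pi\subseteq Q\times\Sigma\times Q\times\Sigma$ of rules. After adding unused symbols, we may and do assume that $\Sigma$ is a non-zero vector space over $\F_3$. We identify a fixed line of $\Sigma$ with $\F_3=\{0,1,2\}$.

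A \emph{configuration of size $n$} is a pair $(q,w)\in Q\times\Sigma^n$. The rule $(q,s,q',s')$ allows the steps
\[
(q,sw)\longrightarrow(q',ws'),\qquad w\in\Sigma^{n-1}.
\]
We say that it reads $s$ and writes $s'$. Two configurations are \emph{connected} if they are joined by a sequence of steps, each taken forwards or backwards. Their \emph{distance} is the least length of such a sequence. The machine is \emph{deterministic} if each pair $(q,s)$ begins at most one rule. In that case backward steps do not help in reaching a final configuration. This is a well-known observation, see \cite{LP}.

\begin{lem}\label{determ}
Assume the machine is deterministic, and let $C'$ be a configuration which has no successor or is its own successor. Then $C$ is connected to $C'$ if and only if the computation from $C$ reaches $C'$. In that case, their distance is the number of steps needed to reach $C'$.
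\end{lem}
\begin{proof}
Let $\tau(C)\in\mathbb N\cup\{\infty\}$ be this number of steps. For a step $C_1\to C_2$ we have $\tau(C_1)=\tau(C_2)+1$, unless $C_1=C_2=C'$. So, along any path starting at $C'$, the function $\tau$ stays finite and changes by at most one at each step.
\end{proof}

\begin{ex}\label{counter}
The \emph{counter} has two states $c,d$ and the five rules
\[
(c,1,c,0),\quad(c,0,d,1),\quad(d,0,d,0),\quad(d,1,d,1),\quad(d,2,c,2).
\]
Regard $w\in\{0,1\}^{n-1}$ as a binary number with its lowest digit first. If $w\neq1^{n-1}$, then $n$ steps lead from $(c,w2)$ to $(c,w'2)$, where $w'$ is the next number. From $(c,1^{n-1}2)$, the machine reaches $(c,2\,0^{n-1})$ in $n-1$ steps and stops. By Lemma \ref{determ}, the distance from $(c,0^{n-1}2)$ to $(c,2\,0^{n-1})$ is $n2^{n-1}-1$.
\end{ex}

\begin{ex}\label{tester}
The \emph{tester} has three states $p_0,p_1,p_2$ and the rules
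\[
r_1=(p_0,0,p_1,1),\quad r_2=(p_1,0,p_1,0),\quad r_3=(p_1,1,p_2,0).
\]
It writes a $1$, waits for it to come back and erases it. So it leads from $(p_0,0^n)$ to $(p_2,0^n)$ for every $n\ge1$. We use it in Section 6.
\end{ex}

\subsection{The solution attached to a machine}
Let $(Q,\Sigma,\Pi)$ be a queue machine. For each $a\in\Sigma$ take a letter $[a]$, and let $[\Sigma]$ be the set of these letters. Put
\[
A=Q\cup[\Sigma],\qquad B=\Pi\times\Sigma\times\Z/2 .
\]
Let $r=(q,s,q',s')$ be a rule, and let $\pi_r$ be the permutation of $Q$ which exchanges $q$ and $q'$ (the identity if $q=q'$). We define $\theta$ by giving the relations of $\Gamma$:
\begin{align}
(r,l,e)\,[a]&=[l-a]\,(r,\,l+a,\,e), &&a\in\Sigma,\label{tape}\\
(r,l,e)\,p&=\pi_r(p)\,(r,\,l-s,\,e+\varepsilon), &&p\in Q,\label{state}
\end{align}
where $\varepsilon=0$ if $p=q$ and $l=s'-s$, and $\varepsilon=1$ otherwise.

The maps $g_b$ and $f_a$ are clearly bijective. So is $\theta$. In \eqref{tape} the map $(l,a)\mapsto(l-a,l+a)$ is invertible over $\F_3$, and from the right side of \eqref{state} one recovers $r$, $p$, $l$ and $e$ in this order. So we have a two-block solution. We denote its structure group by $\Gamma$, and prove the following result.

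\begin{thm}\label{simulation}
For every power $n$ of $3$ there is a bijection $E:\Sigma^n\to[\Sigma]^n$, computable in time polynomial in $n$, with $E(0^n)=[0]^n$ and with the following property. Two configurations $(q,w)$ and $(q',w')$ of size $n$ are connected if and only if $qE(w)$ and $q'E(w')$ are conjugate in $\Gamma$. In that case, their distance is the least length of a conjugating element.
\end{thm}

\subsection{Proof of Theorem \ref{simulation}}
We first show that the relations \eqref{tape} operate a queue.

\begin{lem}\label{queue}
Let $n$ be a power of $3$. There is a bijection $E:\Sigma^n\to[\Sigma]^n$, computable in polynomial time, such that $E(0^n)=[0]^n$ and
\begin{equation}\label{shift}
(r,l,e)\,E(y_0y_1\cdots y_{n-1})=E\big(y_1\cdots y_{n-1}(l-y_0)\big)\,(r,\,l+y_0,\,e)
\end{equation}
for all $(r,l,e)\in B$ and all $y_0,\dots,y_{n-1}\in\Sigma$.
\end{lem}
\begin{proof}
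For $x\in\Sigma^n$ put $[x]=[x_1]\cdots[x_n]$ and $\sigma(x)=\sum_ix_i$. Define $n\times n$ matrices over $\F_3$ by $(Px)_i=\sum_{j<i}x_j$ and $D=P-I$, and let $\mathbf1=(1,\dots,1)\in\F_3^n$. Applying \eqref{tape} $n$ times gives
\begin{equation}\label{row}
(r,l,e)\,[x]=[x']\,(r,\,l+\sigma(x),\,e),\qquad x'=Dx+l\mathbf1 .
\end{equation}
Since $P^n=0$ and $n$ is a power of $3$, we have $D^n=P^n-I=-I$. Next, $(P^j\mathbf1)_i=\binom{i-1}{j}$, so $\sigma(P^j\mathbf1)=\binom n{j+1}$. In $\F_3$, this is $0$ for $0\le j<n-1$ and $1$ for $j=n-1$. By expanding $(P-I)^j$, we see that $\sigma(D^j\mathbf1)$ takes the same values.

Put $\eta_j(x)=\sigma(D^jx)$ and $\eta=(\eta_0,\dots,\eta_{n-1})$. Then $\eta_n=-\eta_0$, and $\eta_j(x')=\eta_{j+1}(x)+\sigma(D^j\mathbf1)\,l$. Hence
\begin{equation}\label{eta}
\eta(x')=\big(\eta_1(x),\dots,\eta_{n-1}(x),\,l-\eta_0(x)\big).
\end{equation}
By applying \eqref{eta} $n$ times with suitable values of $l$, we can reach any element of $\Sigma^n$. So the linear map $\eta:\Sigma^n\to\Sigma^n$ is surjective, and hence bijective. Define $E(y)=[\eta^{-1}(y)]$. It is computed by inverting an $n\times n$ matrix over $\F_3$, and \eqref{shift} follows from \eqref{row} and \eqref{eta}.
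\end{proof}

Call an element of $\Gamma$ \emph{marked} if it has the form $pw$, where $p\in Q$ and $w$ is a reduced word in $[\Sigma]^\pm$. Inverse letters are allowed here because they occur in Section 6. The next lemma breaks a conjugation between marked elements into conjugations by single letters.

\begin{lem}\label{chain}
Let $u,u'$ be marked and let $gug^{-1}=u'$. Put $m=|g|_B$. Then there are marked elements $u=u_0,u_1,\dots,u_m=u'$ and letters $b_i\in B^\pm$ such that $u_i=b_iu_{i-1}b_i^{-1}$. If $u\in Q[\Sigma]^n$, then every $u_i$ lies in $Q[\Sigma]^n$.
\end{lem}
\begin{proof}
Write $g=hv$ with $h\in F_A$ and $v\in F_B$. Put $u''=vuv^{-1}=h^{-1}u'h\in F_A$. Marked words are cyclically reduced, so for $k\ge1$ we have
\[
|u''^k|=|vu^kv^{-1}|_A=|u^k|=k|u| .
\]
Thus $u''$ is cyclically reduced of length $|u|$. Being conjugate to $u'$ in the free group $F_A$, it is a cyclic permutation of $u'$.

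Let $v=b_m\cdots b_1$ be reduced. Starting from $u_0=u$, move $b_i$ across the word $u_{i-1}$ by the relations \eqref{signed}. This gives $b_iu_{i-1}=u_ib_i'$, where $b'_i\in B^\pm$ and $u_i$ is a word with $|u|$ letters. The word $u_i$ is reduced, since $|u_i|_A=|u_{i-1}|_A$. The relations preserve the sign of the letter in each position, and whether it comes from $Q$ or from $[\Sigma]$. So $u_i$ is marked, and the last assertion holds.

Now $u''v=vu=u_mb'_m\cdots b'_1$. By Proposition \ref{trees}, $u_m=u''$ and $b'_m\cdots b'_1=v$. Since $v$ is reduced of length $m$, we get $b'_i=b_i$ for all $i$. Finally, $u''=u_m$ is a cyclic permutation of $u'$ which begins with its only letter from $Q$. So $u_m=u'$.
\end{proof}

\begin{lem}\label{onestep}
Let $b=(r,l,e)\in B$, with $r=(q,s,q',s')$, and let $pw$ and $p'w'$ be marked. Then $b\,pw\,b^{-1}=p'w'$ if and only if $p=q$, $p'=q'$, $l=s'-s$ and
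\begin{equation}\label{inout}
(r,\,s+s',\,e)\,w=w'\,(r,\,s'-s,\,e).
\end{equation}
In that case, \eqref{inout} is a consequence of the relations \eqref{tape} alone.
\end{lem}
\begin{proof}
Move $b$ across $p$ by \eqref{state}, and then across $w$ by \eqref{tape}. This gives $b\,pw=\pi_r(p)\tilde w\,\tilde b$, where $\tilde w$ is a word in $[\Sigma]^\pm$ and $\tilde b\in B$. By Proposition \ref{trees}, the required equality holds if and only if $\pi_r(p)=p'$, $\tilde w=w'$ in $F_A$, and $\tilde b=b$.

The relations \eqref{tape} do not change the last coordinate of a letter of $B$. So $\tilde b=b$ forces $\varepsilon=0$, that is $p=q$ and $l=s'-s$. Then $\pi_r(p)=q'$, and the letter that enters $w$ is $(r,s'-2s,e)=(r,s+s',e)$. The remaining conditions $\tilde w=w'$ and $\tilde b=b$ are now equivalent to \eqref{inout}, and they derive it from \eqref{tape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simulation}]
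Take $E$ from Lemma \ref{queue}. Let $w=E(y_0\cdots y_{n-1})$, and compare \eqref{inout} with the case $l=s+s'$ of \eqref{shift}. The letters on the right agree if and only if $s+s'+y_0=s'-s$, that is $y_0=s$. In that case \eqref{inout} says that $w'=E(y_1\cdots y_{n-1}s')$.

So, by Lemma \ref{onestep}, there is $b\in B$ with $b\,pE(y)\,b^{-1}=p'E(y')$ if and only if $(p,y)\to(p',y')$ is a step of the machine. Letters of $B^{-1}$ then correspond to backward steps. Hence a path of length $m$ between two configurations gives a conjugating element of length at most $m$. Conversely, by Lemma \ref{chain}, a conjugating element $g$ gives a path of length $|g|_B$, which is at most the length of $g$.
\end{proof}

\begin{ex}
For $n=3$ we have $\eta(x)=(x_1+x_2+x_3,\ x_1-x_3,\ x_1-x_2+x_3)$. So $E(002)=[2][2][2]$ and $E(021)=[2][1][0]$. The first step of the counter is $(c,002)\to(d,021)$, and it uses the rule $r=(c,0,d,1)$. With $b=(r,1,0)$, the relations indeed give $b\cdot c[2][2][2]=d[2][1][0]\cdot b$. For the counter alone, with $\Sigma=\F_3$, the solution has $5+30$ elements, and its structure group already has exponential conjugator length.
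\end{ex}

\section{The conjugacy problem is PSPACE-complete}
\subsection{Turing machines}
It is classical that a queue can simulate a tape. We need a version in which the size of the queue is constant. Let $\mathcal T$ be a deterministic Turing machine with one tape, infinite to the right, and with blank symbol $0$. We assume that it never leaves the left end of the tape. Let $\Lambda$ consist of the tape symbols, the pairs (state, symbol) which mark the position of the head, and a separator $\#$. We embed $\Lambda$ in a vector space $\Sigma$ so that the blank is the zero vector. For an input $w$, let $\hat w$ be the non-empty word over $\Lambda$ such that the initial tape is $\hat w00\cdots$.

\begin{lem}\label{turing}
There is a deterministic queue machine, with two distinguished states $q_0$ and $q_1$, such that the following holds for every input $w$ and every $n\ge|\hat w|$. The configurations $(q_0,\hat w0^{n-|\hat w|})$ and $(q_1,0^n)$ are connected if and only if $\mathcal T$ accepts $w$ without leaving the first $n$ cells.
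\end{lem}
\begin{proof}
Run $\mathcal T$ on $n$ cells placed between two separators. We agree that a head which moves onto a separator is erased, and that a tape with no head or with a halted head stays unchanged. This gives words $W_0=\hat w0^{n-|\hat w|},W_1,W_2,\dots$ of length $n$. There is a map $\Phi:\Lambda^3\to\Lambda$, independent of $n$, such that $W_{i+1}$ is obtained by applying $\Phi$ to the consecutive triples of $\#W_i\#$. We may require that $\Phi(a,\#,a')=\#$ for all $a,a'$.

Take $Q=\Lambda^2\cup\{q_1\}$ and $q_0=(\#,\#)$. In the state $(a,a')$, on reading $s\in\Lambda$, the machine writes $\Phi(a,a',s)$ and enters the state $(a',s)$. The only exception is when $s$ carries an accepting state of $\mathcal T$. Then it writes $0$ and enters $q_1$. In the state $q_1$, it writes $0$ and stays in $q_1$, whatever it reads.

Starting from $(q_0,W_0)$, the machine writes $\#W_1\#W_2\cdots$ and reads $W_0\#W_1\#\cdots$, until it reads an accepting state. If this happens, it then fills the queue with zeros and reaches $(q_1,0^n)$. If not, it never enters $q_1$. Since $(q_1,0^n)$ is its own successor, Lemma \ref{determ} applies.
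\end{proof}

\subsection{The lower bounds}\label{thegroup}
We now fix the groups of Theorems \ref{A} and \ref{B}. Let $\mathcal T_1$ accept a PSPACE-complete language in polynomial space, and let $\mathcal T_2$ accept an undecidable language. Consider the two queue machines given by Lemma \ref{turing}, the counter and the tester. Take them over a common alphabet $\Sigma$ and with disjoint sets of states, and form their union. A path of configurations in the union stays within one of the four machines.

Let $\Gamma$ be the structure group attached to the union, and let $M$ and $G=\Gamma\times\Z^2$ be given by Theorem \ref{garside}. The assertions of Theorems \ref{A} and \ref{B} on the structure of these groups were proved in Section 3. The projection $G\to\Gamma$ does not increase length. So two elements of $\Gamma$ are conjugate in $G$ if and only if they are conjugate in $\Gamma$, and the least length of a conjugating element is the same in both groups.

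\begin{proof}[Proof of Theorem \ref{A}$(i)$, $(ii)$ and of their analogues for $\Gamma$]
The upper bounds for both groups follow from Proposition \ref{upper}.

Given an input $w$ of $\mathcal T_1$, compute a power $n$ of $3$, of polynomial size, which is at least $|\hat w|$ and at least the space bound of $\mathcal T_1$. Then compute the words
\[
u=q_0E(\hat w0^{n-|\hat w|}),\qquad u'=q_1[0]^n,
\]
where $q_0,q_1$ are the distinguished states for $\mathcal T_1$. This takes polynomial time. By Lemma \ref{turing} and Theorem \ref{simulation}, $u$ and $u'$ are conjugate if and only if $\mathcal T_1$ accepts $w$. They are rigid by Theorem \ref{garside}. This proves $(i)$.

For $(ii)$, take the rigid elements $cE(0^{n-1}2)$ and $cE(2\,0^{n-1})$. By Example \ref{counter} and Theorem \ref{simulation}, they are conjugate, and a shortest conjugating element has length $n2^{n-1}-1$. The $n2^{n-1}$ configurations of the computation give distinct rigid conjugates, and all of these lie in the set of sliding circuits.
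\end{proof}

The existence of roots is decidable in every Garside group \cite{Lee}. This problem can be hard as well.

\begin{cor}
There is a Garside group in which deciding whether an element is a square is PSPACE-hard.
\end{cor}
\begin{proof}
Let $H=(G\times G)\rtimes\langle t\rangle$, where $t$ has infinite order and exchanges the two factors. Such a semidirect product of a Garside group is Garside \cite{Lee}. A square root of $(u,u')t^2$ must have the form $(g,h)t$, and $((g,h)t)^2=(gh,hg)t^2$. So $(u,u')t^2$ is a square if and only if $u$ and $u'$ are conjugate in $G$.
\end{proof}

\begin{rem}
The lattice $(G,\dv)\cong L(T_A)\times L(T_B)$, together with the action of $\Delta$, depends only on $|A|$ and $|B|$. It is the same for $\theta(b,a)=(a,b)$, where the group is $F_A\times F_B\times\Z^2$ and conjugacy is decidable in linear time. So the divisibility lattice of a Garside group does not determine its conjugator length or, unless $\mathrm P=\mathrm{PSPACE}$, whether its conjugacy problem is in $\mathrm P$.
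\end{rem}

\section{The solvability of equations is undecidable}
Conjugation does not change the size of a configuration. To simulate an arbitrary computation, we make this size an unknown. Throughout this section, $\Gamma$ and $G$ are the groups of Section \ref{thegroup}.

\subsection{Equations that define the powers of three}
Fix a rule $r$, and put $b_0=(r,0,0)$ and $b_1=(r,0,1)$. Recall the states $p_0,p_2$ of the tester.

\begin{prop}\label{powers}
Let $x\in\Gamma$. There is $y\in\Gamma$ such that
\begin{equation}\label{system}
x[0]=[0]x,\qquad xb_0=b_0x,\qquad xb_1=b_1x,\qquad y\,p_0x\,y^{-1}=p_2x
\end{equation}
if and only if $x=[0]^n$, where $n$ is a power of $3$.
\end{prop}
\begin{proof}
By \eqref{tape}, the letter $[0]$ commutes with $b_0$ and $b_1$. So the condition is sufficient, by Example \ref{tester} and Theorem \ref{simulation}.

Conversely, assume \eqref{system}, and write $x=vh$ with $v\in F_B$ and $h\in F_A$. Then $v^{-1}b_iv=hb_ih^{-1}$, and $|hb_ih^{-1}|_B=1$. So $v^{-1}b_iv$ has length one in the free group $F_B$, which implies $v\in\langle b_i\rangle$. As this holds for $i=0$ and $i=1$, we get $v=1$. Thus $x$ lies in $F_A$ and commutes with $[0]$, so $x=[0]^n$ for some $n\in\Z$.

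To determine $n$, let $t$ be an indeterminate and put $\mu=(t+1)/(t-1)\in\F_3(t)$. To the letters of $B$ and $[\Sigma]$ we assign affine bijections of $\Sigma\otimes\F_3(t)$:
\[
\varphi(r',l,e):z\mapsto tz+l,\qquad\varphi([a]):z\mapsto\mu z+(1-\mu)a .
\]
They satisfy the relations \eqref{tape}, because $t(1-\mu)=t/(t-1)=2\mu-1$ in characteristic $3$. For the rule $r_i=(q,s,q',s')$ of the tester, put
\[
\alpha_i(z)=tz+s+s',\qquad\beta_i(z)=tz+s'-s .
\]
By Lemma \ref{onestep}, if a letter of $B$ with first coordinate $r_i$ conjugates the marked element $qw$ to $q'w'$, then $\varphi(w')=\alpha_i\varphi(w)\beta_i^{-1}$.

Apply Lemma \ref{chain} to $p_0[0]^n$ and $p_2[0]^n$. By Lemma \ref{onestep}, the rules that occur form a path from $p_0$ to $p_2$ in the graph with an edge $r_1$ from $p_0$ to $p_1$, a loop $r_2$ at $p_1$, and an edge $r_3$ from $p_1$ to $p_2$. An edge followed by its reverse has no effect on $\varphi(w)$. After all such pairs are cancelled, the path is $r_1r_2^{m-1}r_3$ for some $m\in\Z$. Hence
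\[
\varphi([0]^n)\,\beta_3\beta_2^{m-1}\beta_1=\alpha_3\alpha_2^{m-1}\alpha_1\,\varphi([0]^n).
\]
Evaluating at $z=0$ gives $\mu^n(t^m-1)=t^m+1$. So $m\ne0$ and
\[
\Big(\frac{t+1}{t-1}\Big)^n=\frac{t^m+1}{t^m-1}.
\]
At $t=\infty$ the left side equals $1$, while the right side equals $-1$ if $m<0$. So $m>0$. The right side then has a pole at $t=1$, so $n>0$. Both fractions are in lowest terms, and therefore $(t-1)^n=t^m-1$. It follows that $m=n$ and that $1$ is the only $n$th root of unity in characteristic $3$. That is, $n$ is a power of $3$.
\end{proof}

\subsection{Proof of Theorem \ref{A}$(iii)$}
Let $w$ be an input of $\mathcal T_2$, write $\hat w=s_1\cdots s_m$, and let $q_0,q_1$ be the distinguished states for $\mathcal T_2$. Put
\[
v=(r,s_m,0)\cdots(r,s_1,0),\qquad v'=(r,-s_m,0)\cdots(r,-s_1,0).
\]
Let $n\ge m$ be a power of $3$. With $l=y_0$, formula \eqref{shift} removes the first symbol of the queue and appends a zero, and the letter on its right side has middle coordinate $2y_0=-y_0$. Applying this $m$ times gives $vE(\hat w0^{n-m})=[0]^nv'$, that is
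\begin{equation}\label{load}
E(\hat w0^{n-m})=v^{-1}[0]^nv'.
\end{equation}
The elements $v$ and $v'$ do not depend on $n$.

Choose a power $K\ge m$ of $3$. Consider the system in the unknowns $x,y,z$ which consists of \eqref{system} and the equation
\[
z\,\big(q_0v^{-1}x^Kv'\big)\,z^{-1}=q_1x^K .
\]
It can be computed from $w$. By Proposition \ref{powers} and \eqref{load}, it has a solution in $\Gamma$ if and only if $q_0E(\hat w0^{n-m})$ and $q_1[0]^n$ are conjugate for some power $n\ge K$ of $3$. By Theorem \ref{simulation} and Lemma \ref{turing}, this holds if and only if $\mathcal T_2$ accepts $w$, which is undecidable.

The coefficients of the system lie in $\Gamma$, and $\Gamma$ is a retract of $G$. So the system has a solution in $G$ if and only if it has one in $\Gamma$. This completes the proofs of Theorems \ref{A} and \ref{B}. \qed

\end{document}
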